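# The sharp entropy gap for Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Kähler metric in the anticanonical class of a Fano manifold other than $\mathbb{CP}^n$ has $\boldsymbol\nu$-entropy at most $\log(2n^n/n!)-n$. Equality holds only for the Kähler–Einstein metrics on the quadric and on $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$. No curvature bound or K-stability is assumed. This determines the optimal constant in B. Wang's entropy conjecture for Fano manifolds, and gives a sharp entropy criterion for the Ricci flow to converge to a Fubini–Study metric. The underlying estimate extends the volume gap theorems of Li–Miao and Li–Miao–Zhang to Bakry–Émery curvature.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Almost optimal filtrations. 4. Monotonicity along a general minimal rational curve. 5. The entropy estimates. 6. Gap and stability theorems. 7. Further Questions.

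## 1. Introduction

Perelman's entropy $\boldsymbol\nu(M,g)$ is scale invariant and does not decrease along the Ricci flow [Pe]. In [W], B. Wang proved a pseudo-locality theorem whose only hypothesis is a lower bound on the localized entropy. He proposed that entropy should also replace the Ricci curvature and volume hypotheses of his global stability theorems.

The Kähler form of this proposal is Conjecture 9.2 of [W]. It says that $\mathbb{CP}^n$ has the largest entropy among Fano manifolds, and that a metric whose entropy is within some $\epsilon(n)$ of the maximum flows to a Fubini–Study metric. Wang also asked for the sharp value of $\epsilon(n)$. We find this value and the metrics that realize it.

Let $n\ge2$ be the complex dimension. By a *Fano metric* we mean a Kähler metric on a Fano manifold whose class is proportional to $c_1$. For the Kähler–Einstein metrics on projective space, on the quadric $Q^n$ and on $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$, one has

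$$\boldsymbol\nu(\mathbb{CP}^n)=\log\frac{(n+1)^n}{n!}-n,\qquad \boldsymbol\nu(Q^n)=\boldsymbol\nu(\mathbb{CP}^1\times\mathbb{CP}^{n-1})=\log\frac{2n^n}{n!}-n .$$

**Theorem 1.1 (Sharp entropy gap).** *Suppose $g$ is a Fano metric on $M^n$, and $M$ is not biholomorphic to $\mathbb{CP}^n$. Then*

$$\boldsymbol\nu(M,g)\le\log\frac{2n^n}{n!}-n. \tag{1.1}$$

*Equality holds if and only if $g$ is Kähler–Einstein and $M$ is $Q^n$ or $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$.*

If $g$ is Kähler–Einstein, its entropy is determined by $c_1^n$. Then (1.1) is the inequality $c_1^n\le2n^n$ of Li–Miao [LM], which refines Fujita's bound $c_1^n\le(n+1)^n$ in [Fu].

For a general Fano metric, volume gives only $\boldsymbol\nu\le\log(c_1^n/n!)-n$, and this is too weak. The blow-up of $\mathbb{CP}^n$ at a point has $c_1^n>2n^n$ for $n\ge3$. The bundle $\mathbb P(\mathcal O\oplus\mathcal O(n-1))$ over $\mathbb{CP}^{n-1}$ has $c_1^n>(n+1)^n$ for $n\ge4$. Theorem 1.1 covers these manifolds, and it covers all compact shrinking Kähler–Ricci solitons.

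**Theorem 1.2 (Stability of the normalized Ricci flow under an entropy bound).** *Let $g$ be a Fano metric on $M^n$, and set*

$$\epsilon_n:=\log\frac{(n+1)^n}{2n^n}.$$

*(a) We have $\boldsymbol\nu(M,g)\le\boldsymbol\nu(\mathbb{CP}^n)$. Equality holds exactly when $(M,g)$ is biholomorphic-isometric to $(\mathbb{CP}^n,g_{FS})$ up to scaling.*

*(b) If $\boldsymbol\nu(M,g)>\boldsymbol\nu(\mathbb{CP}^n)-\epsilon_n$, then $M\cong\mathbb{CP}^n$, and the normalized Ricci flow from $g$ converges exponentially to a Fubini–Study metric. This fails if $\epsilon_n$ is replaced by any larger number.*

*(c) There is $\epsilon_n'>0$ with the following property. If $\boldsymbol\nu(M,g)>\boldsymbol\nu(\mathbb{CP}^n)-\epsilon_n-\epsilon_n'$, then $M$ is $\mathbb{CP}^n$, $Q^n$ or $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$, and the flow converges exponentially to a symmetric Kähler–Einstein metric.*

Parts (a) and (b) are Conjecture 9.2 of [W] with its optimal constant. The numbers $\epsilon_n$ increase from $\log\frac98$ to $1-\log2$. The constant $\epsilon'_n$ is not explicit.

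Theorem 1.1 is a special case of a comparison theorem that holds in every Kähler class. Put $dV=(2\pi)^{-n}\omega^n/n!$.

**Theorem 1.3 (Gap theorem for Bakry–Émery curvature).** *Suppose $(M^n,\omega)$ is a compact Kähler manifold and $f$ is a smooth function with*

$$Rc(\omega)+\sqrt{-1}\partial\bar\partial f\ge\omega,\qquad\int_Me^{-f}dV=1. \tag{1.2}$$

*If $M$ is not biholomorphic to $\mathbb{CP}^n$, then*

$$\int_Mfe^{-f}dV\le\log\frac{2n^n}{n!}. \tag{1.3}$$

*Equality holds if and only if $f$ is constant, $Rc(\omega)=\omega$, and $M$ is $Q^n$ or $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$.*

For constant $f$, the left side of (1.3) is the logarithm of the volume. That case is the theorem of Li–Miao–Zhang [LMZ], which sharpened the gap of K. Zhang and Y. Liu [Z]. We use [LMZ] only to identify the equality case.

The proof also relates entropy to the degrees of minimal rational curves, with constants independent of the dimension.

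**Theorem 1.4 (Entropy and minimal rational curves).** *Suppose $g$ is a Fano metric on $M^n$, and $M$ contains a minimal rational curve of anticanonical degree $d\le n$. Then*

$$\boldsymbol\nu(M,g)\le\boldsymbol\nu(\mathbb{CP}^{d-1}\times\mathbb{CP}^{n+1-d})+\log\frac4e .$$

*Consequently,*

$$\min\{d,\,n+2-d\}\le\frac{16}{\pi}\,e^{2\boldsymbol\nu(\mathbb{CP}^n)-2\boldsymbol\nu(M,g)} .$$

The main ideas and their sources are as follows.

*Outline proof of Theorems 1.1, 1.3 and 1.4.* The left side of (1.3) is bounded by the $H$-invariant of any filtration of the section ring. This invariant comes from [TZZZ], [DS] and [HL], and its convexity was exploited in [BLXZ]. We derive the properties we need from Berndtsson's theorem [Be]. An almost minimizing filtration gives a probability measure on each Okounkov body. The measure has large entropy, and its barycenter obeys a linear inequality.

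We take the Okounkov body along a minimal rational curve, with the weights $1$ and $2$ introduced by Li–Miao [LM]. In their setting the measure is uniform, so counting sections is enough. In ours the density is unknown, and two further steps are needed.

First, we move the curve while keeping the filtration fixed. Differentiating sections shows that the density is monotone in certain directions. This differentiation technique goes back to [EKL], and Fulger–Lozovanu [FL] applied it to Okounkov bodies at a very general point.

Second, we use the monotone coupling behind a theorem of Efron [Ef]. It divides the body into curves along which the density increases, and which all carry the same one-dimensional problem. This yields an explicit bound. For $d=2$ the bound is exactly (1.3), and for $3\le d\le n-1$ it is strictly smaller. The remaining degrees are covered by known results. ∎

*Outline proof of Theorem 1.2.* Parts (a) and (b) follow from Theorem 1.1 and the convergence of the flow on Kähler–Einstein manifolds. For (c), almost equality forces $c_1^n=2n^n$ and K-semistability, so that [LM] applies. ∎

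**List of important notations**

- $V_j=(j+1)^j/j!$. Thus $2V_{n-1}=2n^n/n!$.
- $\mathcal N=\int_Mfe^{-f}dV$.
- $h(P)$: the entropy $-\int p\log p$ of a probability measure $P$ with density $p$. Expectation is written $\mathbb E$.
- $\hat F$, $Z(F)$: the concave transform and partition function of a filtration (Section 2).
- $\Lambda(F)$, $H(F)$: its slope and $H$-invariant (Section 3).
- $k=d-1$ and $l=n-k$, for a minimal rational curve of degree $d$.
- $\psi(\epsilon|n)$: a quantity that tends to $0$ with $\epsilon$ when $n$ is fixed.

Section 2 collects the known results we use. Sections 3 and 4 construct the measure and prove its monotonicity. Section 5 estimates its entropy, and Section 6 proves the four theorems. Section 7 lists some problems that remain open.

## 2. Preliminaries

Recall that

$$\mathcal W(g,f,\tau)=\int_M\{\tau(R+|\nabla f|^2)+f-2n\}(4\pi\tau)^{-n}e^{-f}dv .$$

The entropy $\boldsymbol\nu(M,g)$ is the infimum of $\mathcal W$ over all $\tau>0$ and all $f$ with $\int(4\pi\tau)^{-n}e^{-f}dv=1$. If $Rc(\omega)=\omega$, the infimum is attained by a constant function at $\tau=\frac12$ (cf. [CHI], [LW]). In that case $\boldsymbol\nu=\log(c_1^n/n!)-n$.

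We call $(\omega,f)$ *admissible* if it satisfies (1.2). Then $M$ is Fano.

**Lemma 2.1 (Elementary bounds).** *Let $(\omega,f)$ be admissible.*

*(a) We have $\mathcal N\le\log\int dV\le\log(c_1^n/n!)$. The first inequality is an equality only if $f$ is constant.*

*(b) If $Rc(\omega)+\sqrt{-1}\partial\bar\partial f=\omega$, then $\boldsymbol\nu(M,g)\le\mathcal N-n$.*

*(c) The pair $(\omega,f)$ is a smooth limit of admissible pairs $(\omega_i,f_i)$ with $[\omega_i]/2\pi$ rational.*

*Proof.* (a) The first inequality is Jensen's. The second holds because $\omega$ is dominated by a Kähler form in $2\pi c_1$.

(b) We have $R+\Delta f=2n$ and $\int|\nabla f|^2e^{-f}dV=\int(\Delta f)e^{-f}dV$. Hence $\mathcal W(g,f,\frac12)=\mathcal N-n$.

(c) Since $M$ is Fano, $H^2(M,\mathbb R)=H^{1,1}(M,\mathbb R)$. Perturbing $(1-1/i)\omega$ slightly gives Kähler forms $\omega_i\le\omega$, converging to $\omega$, with $[\omega_i]/2\pi$ rational. Define $f_i$ by $e^{-f_i}dV_i=e^{-f}dV$. This leaves the form $Rc+\sqrt{-1}\partial\bar\partial f$ unchanged. ∎

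A *minimal rational curve* of degree $d$ is a map $\gamma:\mathbb{CP}^1\to M$ with

$$\gamma^*TM\cong\mathcal O(2)\oplus\mathcal O(1)^{k-1}\oplus\mathcal O^{l},\qquad k=d-1,\quad l=n-k .$$

Such a map is an immersion, birational onto its image, with normal bundle $N\cong\mathcal O(1)^{k-1}\oplus\mathcal O^l$. Every Fano manifold contains one [Ko, IV.2]. Let $d(M)\in\{2,\dots,n+1\}$ be the least degree that occurs.

**Theorem 2.2 (Curves of large degree).** *If $d(M)=n+1$, then $M\cong\mathbb{CP}^n$. If $d(M)=n\ge3$, then $c_1^n\le2n^n$.*

*Proof.* The first statement is in [CMS]. For Picard number one, the second is [LM, Proposition 2.11].

For larger Picard number, [CD] shows that $M$ is the blow-up of $\mathbb{CP}^n$ along a smooth codimension two subvariety $\{x_0=q=0\}$ (see also [LM, Theorem 2.9]). Sections of $-mK_M$ are then the forms $\sum_jx_0^jq_j(x_1,\dots,x_n)$ of degree $m(n+1)$ such that $q^{m-j}$ divides $q_j$ for $j<m$. The terms with $j\ge m$ contribute dimension $\binom{mn+n}{n}$. Each of the other $m$ terms contributes at most $\binom{mn+n-1}{n-1}$. Thus $c_1^n\le2n^n$. ∎

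**Theorem 2.3 (Rigidity at volume $2n^n$).**

*(a)* [LM, Theorem 1.1] *A K-semistable Fano manifold with $c_1^n=2n^n$ is $Q^n$ or $\mathbb{CP}^1\times\mathbb{CP}^{n-1}$.*

*(b)* [LMZ, Theorem 1.3] *If $M\not\cong\mathbb{CP}^n$, $Rc(\omega)\ge\omega$ and $\int dV=2V_{n-1}$, then $M$ is one of these two manifolds and $Rc(\omega)=\omega$.*

Fano manifolds of dimension $n$ form a bounded family [KMM]. Intersecting with a very ample divisor, we obtain a constant $C=C(n)$ such that

$$\operatorname{mult}_pD\le C\quad\text{for all }p\in M\text{ and all effective }\mathbb Q\text{-divisors }D\text{ with }-K_M-D\text{ nef}. \tag{2.1}$$

The letter $C$ keeps this meaning throughout.

Next we recall filtrations. Let $L$ be an ample $\mathbb Q$-line bundle, and fix $r$ such that $rL$ is very ample. Put $\mathcal R_m=H^0(M,mL)$, where $m$ runs over the positive multiples of $r$.

A *filtration* $F$ assigns a real number $F(s)$ to each nonzero $s\in\mathcal R_m$, subject to three conditions:

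- each set $F^\lambda\mathcal R_m=\{F\ge\lambda\}\cup\{0\}$ is a linear subspace;
- $F(ss')\ge F(s)+F(s')$;
- $F(s)/m$ is bounded.

A basis $\{s_j\}$ is *adapted* to $F$ if $F(\sum c_js_j)=\min_{c_j\ne0}F(s_j)$. Any two filtrations $F,G$ have a common adapted basis. Their sum is the filtration $(F+G)^\lambda=\sum_{\alpha}F^\alpha\cap G^{\lambda-\alpha}$. In a common adapted basis its values are $F(s_j)+G(s_j)$.

Fix a holomorphic chart of $M$ and an additive total order $\prec$ on $\mathbb Z^n$ for which the coordinate vectors are positive. Let $\operatorname{val}(s)$ be the least exponent in the Taylor series of $s$. We call $\operatorname{val}$ a *valuation* if its values on rational functions generate $\mathbb Z^n$ and $\operatorname{val}(s)/m$ is bounded.

The *Okounkov body* $\Delta$ is the closure of the set of points $\operatorname{val}(s)/m$. The *concave transform* $\hat F:\Delta\to\mathbb R$ is the bounded concave function whose hypograph is the closure of

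$$\{(\operatorname{val}(s)/m,\lambda):\ s\in\mathcal R_m\setminus\{0\},\ \lambda\le F(s)/m\}.$$

**Proposition 2.4 (Equidistribution).**

*(a) The body $\Delta$ is convex and has volume $L^n/n!$. For bases of $\mathcal R_m$ adapted to $F$,*

$$Z(F):=\lim_{m\to\infty}m^{-n}\sum_je^{-F(s_j)/m}=\int_\Delta e^{-\hat F}du .$$

*(b) Suppose $w$ is a linear function such that $u\prec u'$ implies $w(u)\le w(u')$. Then $v=w\circ\operatorname{val}$ is a filtration, and $F+tv$ has concave transform $\hat F+tw$ for $t\ge0$.*

*Proof.* Part (a) is the theorem of Lazarsfeld–Mustață [LMu] and Boucksom–Chen [BC]. It is often stated for flags. Its proof uses only the asymptotics of semigroups and applies to the valuations above; see [KK], [Bo].

For (b), choose for each value $u$ of $\operatorname{val}$ on $\mathcal R_m$ a section $s_u$ that maximizes $F$ among sections with that value. The $s_u$ form a basis adapted to both $F$ and $v$. So the maximum of $F+tv$ among sections with value $u$ is $F(s_u)+tw(u)$. ∎

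## 3. Almost optimal filtrations

In this section we replace the metric by a probability measure on an Okounkov body. Here and in Section 4, $(\omega,f)$ is admissible and $[\omega]=2\pi c_1(L)$ for an ample $\mathbb Q$-line bundle $L$. Pointwise norms of sections are taken with a Hermitian metric on $L$ of curvature $\omega$.

For a basis $\{s_j\}$ of $\mathcal R_m$ and a real vector $\lambda=(\lambda_j)$, define

$$\Psi(\lambda)=-\log\int_M\Big(\sum_je^{m\lambda_j}|s_j|^2\Big)^{-1/m}e^{-f}dV .$$

**Lemma 3.1 (Convexity).** *The function $\Psi$ is convex.*

*Proof.* For a complex vector $\zeta$, let $\varphi=\frac1m\log\sum|e^{m\zeta_j/2}s_j|^2$. Then $\omega+\sqrt{-1}\partial\bar\partial\varphi\ge0$ jointly in the point of $M$ and in $\zeta$. By (1.2), $e^{-\varphi-f}dV$ is a family of metrics on $-K_M$ whose total curvature is semipositive.

Berndtsson's theorem [Be] says that for such a family, $-\log\int_Me^{-\varphi-f}dV$ is plurisubharmonic in $\zeta$. It depends only on $\operatorname{Re}\zeta$, so it is convex. ∎

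Given a filtration $F$, take an adapted basis and put $\lambda_j=F(s_j)/m$. Define

$$\Lambda_m(F)=\lim_{t\to\infty}\frac{\Psi(t\lambda)}t,\qquad\Lambda(F)=\limsup_{m\to\infty}\Lambda_m(F),\qquad H(F)=\Lambda(F)+\log Z(F).$$

Changing the adapted basis changes $\Psi(t\lambda)$ by an amount bounded for $t\ge0$. Hence $\Lambda_m(F)$ is well defined. It lies between the smallest and the largest $\lambda_j$.

**Lemma 3.2 (Properties of the slope).**

*(a) For $t\ge0$ we have $\Lambda(tF)=t\Lambda(F)$ and $\Lambda(F+tG)\le\Lambda(F)+t\Lambda(G)$.*

*(b) Suppose there are sets $U_t\subset M$, $t\ge0$, of volume at least $ce^{-At}$ with $c>0$. Suppose every section satisfies $\sup_{U_t}|s|^2\le C_se^{-tG(s)}$. Then $\Lambda(G)\le A$.*

*Proof.* For (a), apply Lemma 3.1 in a common adapted basis. The slope at infinity of a convex function is sublinear.

In (b), the integrand defining $\Psi(t\lambda)$ is bounded below on $U_t$, uniformly in $t$. Thus $\Psi(t\lambda)\le At+O(1)$. ∎

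The next inequality is a version of the easy direction in [DS]. We prove it in the form we need.

**Proposition 3.3 (Upper bound by the $H$-invariant).** *Every filtration satisfies $\mathcal N\le H(F)$.*

*Proof.* Choose the adapted basis to be orthonormal in $L^2(dV)$. The Bergman function $B_m=\sum|s_j|^2$ equals $m^n(1+O(1/m))$ uniformly on $M$.

Let $\rho_m$ be the probability density proportional to $B_m^{-1/m}e^{-f}$. Then $\rho_m\to e^{-f}$ uniformly. Put

$$p_j=\int_M\frac{\rho_m}{B_m}|s_j|^2dV,\qquad\text{so that}\qquad\sum_jp_j=1 .$$

The derivative of $\Psi(t\lambda)$ at $t=0$ is $\sum p_j\lambda_j$. By convexity, this is at most $\Lambda_m(F)$. Gibbs' inequality then gives

$$-\sum_jp_j\log p_j\le\Lambda_m(F)+\log\sum_je^{-\lambda_j}.$$

Now apply Jensen's inequality to the concave function $-x\log x$ and the probability measures $|s_j|^2dV$, as in the Berezin–Lieb inequality. Summing over $j$, we get

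$$-\sum_jp_j\log p_j\ge\int_M\rho_m\log\frac{B_m}{\rho_m}\,dV=\mathcal N+n\log m+o(1).$$

Combine the two estimates and let $m\to\infty$. ∎

**Proposition 3.4 (Choice of filtration).** *For each $\epsilon>0$ there is a filtration $F$ with the following property. For every valuation, the probability measure $P=Z(F)^{-1}e^{-\hat F}du$ on $\Delta$ satisfies*

$$h(P)\ge\mathcal N. \tag{3.1}$$

*If moreover $v=w\circ\operatorname{val}$ is as in Proposition 2.4(b), and $0\le w\le2C$ on $\Delta$, then*

$$\mathbb Ew\le\Lambda(v)+3C\sqrt\epsilon. \tag{3.2}$$

*Proof.* By Proposition 3.3, $\inf H$ is finite. Choose $F_0$ with $H(F_0)\le\inf H+\epsilon$. Let $t_0$ minimize the smooth function $H(tF_0)$ on $[0,1]$, and set $F=t_0F_0$.

If $t_0>0$, the derivative at $t_0$ is non-positive. This means that $\Lambda(F)\le\mathbb E\hat F$. If $t_0=0$, both sides vanish. In either case

$$h(P)=\log Z(F)+\mathbb E\hat F\ge H(F)\ge\mathcal N .$$

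For (3.2), Lemma 3.2(a) and Proposition 2.4(b) give, for $t>0$,

$$-\epsilon\le H(F+tv)-H(F)\le t\Lambda(v)+\log\mathbb Ee^{-tw}\le t\Lambda(v)-t\,\mathbb Ew+2C^2t^2 .$$

Take $t=\sqrt\epsilon/(2C)$. ∎

## 4. Monotonicity along a general minimal rational curve

The filtration in Proposition 3.4 does not depend on the valuation. We are therefore free to choose the valuation in general position with respect to it.

Let $\gamma$ be a minimal rational curve of degree $d\le n$, and let $x$ be the affine coordinate on $\mathbb{CP}^1$. After reparametrizing, assume that $\gamma^{-1}(\gamma(0))=\{0\}$.

Choose a basis $\sigma_1,\dots,\sigma_{k-1}$ of the sections of $N$ that vanish at $\infty$. Complete $\{\sigma_i,x\sigma_i\}$ to a basis of $H^0(N)$ by sections $\tau_1,\dots,\tau_l$.

An *adapted chart* is a chart $(x,y,z)\in\mathbb C\times\mathbb C^{k-1}\times\mathbb C^l$ near $\gamma(0)$ in which $\gamma$ is the $x$-axis, and in which $\partial_{y_i}$ and $\partial_{z_j}$ project to $\sigma_i$ and $\tau_j$ along the axis.

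Write $u=(a,b,c)$ for the exponent of $x^ay^bz^c$, and let $e_x,e_{y_i},e_{z_j}$ be the coordinate vectors. With $|\cdot|$ denoting the sum of the entries, set

$$w(u)=|b|+2|c|,\qquad A=k-1+2l,\qquad\Omega=\{u\in\mathbb R^n_{\ge0}:a+|b|\le d\}.$$

Order exponents by comparing $(w(u),\,|b|+|c|,\,b,\,c,\,a)$ lexicographically. The function $v=w\circ\operatorname{val}$ is the weighted order of vanishing used in [LM].

**Lemma 4.1 (The body of a minimal rational curve).** *In an adapted chart, $\operatorname{val}$ is a valuation. Moreover,*

$$\Delta\subset\Omega,\qquad0\le w\le2C\ \text{ on }\Delta,\qquad\Lambda(v)\le A .$$

*Proof.* Write $O_j$ for terms that vanish to order at least $j$ along the curve. The pair $(w,|b|+|c|)$ equals $(1,1)$ for $y_i$ and $(2,1)$ for $z_j$. For a monomial in $O_2$, both entries are at least $2$. Hence

$$\text{every monomial in }O_2\text{ is higher than every }y_i\text{ and every }z_j. \tag{4.1}$$

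The coframe dual to $\sigma_i,\tau_j$ is algebraic. So there are rational functions of the forms $x+O_1$, $y_i+O_2$ and $z_j+O_2$. By (4.1), their values are the coordinate vectors.

To show that $\Delta\subset\Omega$, cover $\mathbb{CP}^1$ by small discs. Over each disc choose a chart of the same kind along the corresponding branch of $\gamma$. On the disc around $\infty$, use $x\sigma_i$ in place of $\sigma_i$. Two such charts are related by

$$\tilde x=\tilde x(x)+O_1,\qquad\tilde y_i=\varrho(x)y_i+O_2,\qquad\tilde z_j=z_j+O_2,$$

where $\varrho$ is $1$ or $x^{\pm1}$.

Let $s\in\mathcal R_m$ have value $(a,b,c)$, and expand it in $(y,z)$ in each chart. By (4.1), the lowest monomial is $y^bz^c$ in every chart. Its coefficients glue to a nonzero section of $\gamma^*(mL)$. This section vanishes to order $a$ at $0$ and to order at least $|b|$ at $\infty$. By (1.2), $\deg\gamma^*L\le d$. Hence $a+|b|\le md$.

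Since $v(s)\le2\operatorname{mult}_{\gamma(0)}s$, (2.1) gives $w\le2C$ on $\Delta$. In particular, $\Delta$ is bounded.

Finally, for a small fixed $r_0>0$ consider

$$U_t=\{|x|\le r_0,\ |y_i|\le r_0e^{-t/2},\ |z_j|\le r_0e^{-t}\}.$$

Its volume is comparable to $e^{-At}$, and $|s|^2\le C_se^{-tv(s)}$ on it. Lemma 3.2(b) gives $\Lambda(v)\le A$. ∎

**Proposition 4.2 (Monotonicity).** *For every filtration $F$, there are a minimal rational curve of degree $d$ and an adapted chart with the following property. Let $e$ be one of the vectors*

$$-e_{y_i},\qquad e_x-e_{y_i},\qquad-e_{z_j}. \tag{4.2}$$

*If $u\in\Delta$, $\eta>0$ and $u+\eta e\in\mathbb R^n_{\ge0}$, then $u+\eta e\in\Delta$ and $\hat F(u+\eta e)\ge\hat F(u)$.*

*Proof.* We proceed in three steps.

*Step 1. Choose a general curve.*

Since $H^1(\gamma^*TM)=0$, the space of maps $\mathbb{CP}^1\to M$ is smooth near $\gamma$. Let $\{\gamma_t\}_{t\in S}$ be a small connected neighborhood of $\gamma$ in this space. Its tangent spaces are $T_tS=H^0(\gamma_t^*TM)$.

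We have $H^1(N(-1))=H^1(N)=0$. So the sections $\sigma_i,\tau_j$ extend holomorphically in $t$, and they still split the normal bundle. Lift them to vector fields $\tilde\sigma_i,\tilde\tau_j$ along $\gamma_t$ near $x=0$. In a fixed coordinate system of $M$, the formula

$$\Phi_t(x,y,z)=\gamma_t(x)+\sum_iy_i\tilde\sigma_i(t,x)+\sum_jz_j\tilde\tau_j(t,x)$$

defines a holomorphic family of adapted charts. We regard sections as functions by one fixed local trivialization of $rL$.

For a subspace $W=F^\lambda\mathcal R_m$ and an exponent $u$, let $W_t(u)$ consist of the $s\in W$ such that $s\circ\Phi_t$ has no Taylor exponent $\prec u$. This is the common kernel of a family of linear functionals that depend holomorphically on $t$. Outside a proper analytic subset of $S$, the spaces $W_t(u)$ therefore form a holomorphic vector bundle.

There are only countably many pairs $(W,u)$. Fix $t$ outside all the corresponding analytic subsets, and use the chart $\Phi_t$.

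*Step 2. Differentiate sections.*

The map $T_tS\to H^0(N_t)$ is onto. Choose $\zeta\in T_tS$ whose normal part is $\sigma_i$, $x\sigma_i$ or $\tau_j$, according to the choice of $e$ in (4.2). Then

$$\Xi:=(d\Phi_t)^{-1}\partial_\zeta\Phi_t=\Xi_0+\Xi_1 ,$$

where $\Xi_0$ is $\partial_{y_i}$, $x\partial_{y_i}$ or $\partial_{z_j}$ respectively. The remainder $\Xi_1$ is the sum of a multiple of $\partial_x$ and a vector field that vanishes on the axis.

The operator $\Xi_0$ shifts exponents by $e$. It changes the pair $(w,|b|+|c|)$ by $(-1,-1)$ or $(-2,-1)$. Each monomial of $\Xi_1$ changes the first entry by at least $-1$ and the second by at least $0$. So every shift produced by $\Xi_1$ is $\succ e$.

Let $s\in W$ have value $u$, and suppose $u+e$ has non-negative entries. Then $\Xi(s\circ\Phi_t)$ has least exponent $u+e$, and $u+e\prec u$.

Extend $s$ to a local holomorphic section $s_{t'}$ of the bundle $W_{t'}(u)$. Put $\dot s=\partial_\zeta s_{t'}$, which lies in $W$. The function

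$$\partial_\zeta(s_{t'}\circ\Phi_{t'})=\dot s\circ\Phi_t+\Xi(s\circ\Phi_t)$$

has no exponent $\prec u$. Hence $\operatorname{val}(\dot s)=u+e$. We have shown that the set of values of each $F^\lambda\mathcal R_m$ is closed under adding $e$, as long as the entries remain non-negative.

*Step 3. Pass to the limit.*

Approximate $(u,\hat F(u))$ by points from the definition of $\hat F$. Taking powers of sections, we may assume that $m\to\infty$. For $\eta'<\eta$, apply Step 2 $\lfloor\eta'm\rfloor$ times. In the limit, $(u+\eta'e,\hat F(u))$ lies in the hypograph of $\hat F$. Now let $\eta'\to\eta$. ∎

Combining Proposition 3.4, Lemma 4.1 and Proposition 4.2 gives everything we need about $M$.

**Corollary 4.3 (Reduction to a convex body).** *For each $\delta>0$ there are a convex body $\Delta\subset\Omega\cap\{w\le2C\}$ of volume $\int_MdV$ and a probability measure $P$ with bounded positive density on $\Delta$ such that*

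$$h(P)\ge\mathcal N,\qquad\mathbb Ew\le A+\delta .$$

*A point of $\Delta$ that moves within $\mathbb R^n_{\ge0}$ in one of the directions (4.2) stays in $\Delta$, and the density does not increase along the motion.*

## 5. The entropy estimates

We now estimate $h(P)$ by decomposing $\Omega$ into curves. By Lemma 2.1(c), it suffices to prove each estimate for $\mathcal N$ in rational classes. The results of this section therefore hold for all admissible pairs.

Let $q$ be a positive locally integrable function on $(0,\infty)$. Define

$$\mathsf m(T)=\int_0^Tq\,dt,\qquad\bar t(T)=\frac1{\mathsf m(T)}\int_0^Ttq\,dt,\qquad\mathsf U(s)=\int_0^\infty(s-t)_+\,q\,dt .$$

**Lemma 5.1 (Comparison along curves).** *Let $(B,\vartheta_0)$ be a probability space. Let $P$ be a probability measure on $B\times(0,\infty)$ with bounded density relative to $\vartheta_0\otimes q\,dt$. Suppose that on each fibre the density is non-decreasing on an interval $(0,T)$ and vanishes beyond it, where $T$ is a bounded function on $B$. Let $D\ge0$ be the relative entropy of the marginal of $P$ on $B$ with respect to $\vartheta_0$. Then*

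$$h(P)\le-D+\mathbb E\log\mathsf m(T),\qquad\mathbb E\,\bar t(T)\le\mathbb Et. \tag{5.1}$$

*If $\mathsf U$ is log-concave, then for every $\rho>0$,*

$$h(P)\le\log\frac{\mathsf U(\mathbb Et+\rho)}{\rho}. \tag{5.2}$$

*Proof.* On each fibre the conditional entropy is at most $\log\mathsf m(T)$. The conditional mean of $t$ is at least $\bar t(T)$, because the density is non-decreasing. The chain rule for entropy gives (5.1).

Next,

$$\mathsf U(\bar t(T)+\rho)\ge\int_0^T(\bar t(T)+\rho-t)\,q\,dt=\rho\,\mathsf m(T).$$

Since $\log\mathsf U$ is concave and increasing, (5.2) follows from (5.1) and Jensen's inequality. ∎

**Proposition 5.2 (Curves of degree two).** *Suppose $M$ contains a minimal rational curve of degree $2$. Then $\mathcal N\le\log(2V_{n-1})$. If $\mathcal N\ge\log(2V_{n-1})-\epsilon$, then*

$$\Big|\int_MdV-2V_{n-1}\Big|\le\psi(\epsilon|n). \tag{5.3}$$

*Proof.* Here $l=n-1$ and $\Omega=[0,2]\times\mathbb R^l_{\ge0}$. Put $t=|c|$, and let $B$ be the space of pairs $(a,c/|c|)$ with its uniform probability measure. Lebesgue measure on $\Omega$ becomes $\vartheta_0\otimes q\,dt$ with $q=2t^{l-1}/(l-1)!$. Thus

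$$\mathsf m(T)=2V_{n-1}\Big(\frac Tn\Big)^l,\qquad\bar t(T)=\frac{lT}n .$$

By Corollary 4.3, Lemma 5.1 applies and $\mathbb Et\le l+\delta$. Hence $l\,\mathbb E(T/n-1)\le\delta$, and (5.1) gives

$$D+l\,\mathbb E\Big\{\frac Tn-1-\log\frac Tn\Big\}\le\log(2V_{n-1})-\mathcal N+\delta .$$

Both terms on the left are non-negative. Letting $\delta\to0$ proves the first assertion.

For the second, take $\delta=\epsilon$, so that both terms are at most $2\epsilon$. Then $T$ is close to $n$ in probability with respect to the marginal of $P$. By Pinsker's inequality, the same holds with respect to $\vartheta_0$. Since $T\le C$, the volume $|\Delta|=\int_B\mathsf m(T)\,d\vartheta_0$ is within $\psi(\epsilon|n)$ of $2V_{n-1}$. ∎

For $k\ge2$, consider the function

$$p(\alpha)=\frac{(d-\alpha)\alpha^{k-2}}{(k-2)!},\qquad0<\alpha<d .$$

Its integral is $V_k$. Give $\alpha$ the probability density $p/V_k$, and define

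$$\xi=k-1-\alpha,\qquad G_{k,l}=\mathbb E\Big(1+\frac{\xi}{2l+2}\Big)^{l+1}.$$

**Proposition 5.3 (Curves of higher degree).** *Suppose $M$ contains a minimal rational curve of degree $d$, with $3\le d\le n$. Then*

$$\mathcal N\le\log(V_kV_lG_{k,l}).$$

*Proof.* *Step 1. Reduce to two variables.*

Put $\alpha=|b|$ and $\beta=2|c|$, so that $w=\alpha+\beta$. Write

$$a=\theta_0(d-\alpha),\qquad b=\alpha\theta_1,\qquad c=\tfrac12\beta\theta_2 ,$$

where $\theta_0\in[0,1]$ and $\theta_1,\theta_2$ lie in standard simplices. Lebesgue measure on $\Omega$ becomes

$$d\theta\otimes p(\alpha)\,d\alpha\otimes p_1(\beta)\,d\beta,\qquad p_1(\beta)=\frac{\beta^{l-1}}{2^l(l-1)!},$$

where $d\theta$ is the uniform probability measure on the triples $\theta=(\theta_0,\theta_1,\theta_2)$.

For fixed $\theta$, decreasing $\beta$ is a composition of moves in the directions $-e_{z_j}$. Decreasing $\alpha$ is a motion in the direction

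$$\sum_i\theta_{1,i}\{\theta_0(e_x-e_{y_i})+(1-\theta_0)(-e_{y_i})\}.$$

By Corollary 4.3, both operations preserve $\Delta$ and do not increase the density of $P$.

*Step 2. Construct monotone curves.*

For $t>0$ and $\zeta\in(0,1)$, let $\alpha_t(\zeta)$ be the $\zeta$-quantile of the probability density proportional to $p(\alpha)p_1(t-\alpha)$. Put $\beta_t(\zeta)=t-\alpha_t(\zeta)$.

Since $p_1$ is log-concave, the ratio $p_1(t'-\alpha)/p_1(t-\alpha)$ is non-decreasing in $\alpha$ whenever $t'>t$. So $\alpha_t(\zeta)$ is non-decreasing in $t$.

Likewise, $\beta_t(\zeta)$ is the $(1-\zeta)$-quantile of the density proportional to $p_1(\beta)p(t-\beta)$. Since $p$ is log-concave, $\beta_t(\zeta)$ is also non-decreasing in $t$. This is Efron's observation [Ef].

In the coordinates $(\theta,\zeta,t)$, Lebesgue measure on $\Omega$ is $d\theta\otimes d\zeta\otimes q(t)\,dt$, where $q$ is the convolution $p*p_1$. Moreover, $t=w$. By Step 1, $P$ satisfies the hypothesis of Lemma 5.1.

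*Step 3. Evaluate the bound.*

The function $\mathsf U(s)=\int_\Omega(s-w)_+\,du$ is log-concave by Prékopa's theorem. Apply (5.2) with $\rho=2$ and let $\delta\to0$. We obtain

$$e^{\mathcal N}\le\frac12\mathsf U(A+2)=\frac1{2^{l+1}(l+1)!}\int_0^d(A+2-\alpha)^{l+1}p(\alpha)\,d\alpha .$$

Since $A+2-\alpha=2l+2+\xi$, the right side equals $V_kV_lG_{k,l}$. ∎

**Lemma 5.4 (Numerical comparison).** *For $k\ge2$ and $l\ge1$ we have $G_{k,l}\le4/e$. For $k,l\ge2$ we have*

$$G_{k,l}<I_{k,l}:=\frac{2V_{k+l-1}}{V_kV_l}.$$

*Proof.* Put $s=\frac{k-1}{k+2}=\frac{d-2}{d+1}$, so that $0<s<1$.

*Step 1. Bound $G_{k,l}$ from above.*

The variable $Y=\xi+2$ has density proportional to $Y(d-Y)^{d-3}$ on $(0,d)$. Integration by parts gives

$$\mathbb E[\xi\,\phi(Y)]=\frac1d\,\mathbb E[Y(d-Y)\phi'(Y)]$$

for every polynomial $\phi$. So the moments $\kappa_j=\mathbb E\xi^j$ satisfy $\kappa_0=1$, $\kappa_1=0$ and

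$$\kappa_{j+1}=\frac{j}{d+j}\{(d-4)\kappa_j+2(d-2)\kappa_{j-1}\}.$$

In particular, $\kappa_2=2s$. Since $|d-4|\le d-2$, we also have

$$|\kappa_{j+1}|\le sj(|\kappa_j|+2|\kappa_{j-1}|).$$

Define $\bar\kappa_0=1$, $\bar\kappa_1=0$ and $\bar\kappa_{j+1}=j(\bar\kappa_j+2\bar\kappa_{j-1})$. Then $\bar\kappa_2=2$, $\bar\kappa_3=4$ and

$$\sum_j\frac{\bar\kappa_jx^j}{j!}=\frac{e^{-2x}}{(1-x)^2}.$$

By induction, $|\kappa_j|\le s^2\bar\kappa_j$ for $j\ge3$. For these $j$ we also have

$$\binom{l+1}j(l+1)^{-j}\le\frac{l(l-1)}{(l+1)^2\,j!}.$$

Expanding $G_{k,l}$ and using the generating function at $x=\frac12$, we find

$$G_{k,l}\le1+a_ls+b_ls^2,\qquad a_l=\frac l{4(l+1)},\quad b_l=\Big(\frac4e-\frac54\Big)\frac{l(l-1)}{(l+1)^2}. \tag{5.4}$$

This proves $G_{k,l}\le4/e$. For $l=2$ the expansion stops at $j=3$ and gives the better bound

$$G_{k,2}\le1+\frac s6+\frac{s^2}{54}. \tag{5.5}$$

*Step 2. Bound $I_{k,l}$ from below.*

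Let $E(x)=(1+1/x)^x$. Then $V_j/V_{j-1}=E(j)$, and so

$$I_{k,l}=\prod_{j=2}^l\frac{E(j+k-1)}{E(j)}.$$

The series for $-\log\big(1-\frac1{x+1}\big)$ shows that

$$(\log E)'(x)\ge\frac1{2(x+1)^2}+\frac1{3(x+1)^3}.$$

For $l=2$, integrate this from $2$ to $d$. Since $\frac13-\frac1{d+1}=\frac s3$, we get $\log I_{k,2}>\frac s6+\frac s{54}$. Together with (5.5), this proves the case $l=2$.

For $l\ge3$, keep only the first term. Since $\frac{k+2}{k+j}\ge\frac4{j+2}$ for $j,k\ge2$,

$$\log I_{k,l}\ge\sum_{j=2}^l\frac{k-1}{2(j+1)(j+k)}\ge\sum_{j=2}^l\frac{2s}{(j+1)(j+2)}=c_ls,\qquad c_l=\frac{2(l-1)}{3(l+2)}.$$

Thus $I_{k,l}\ge1+c_ls+\frac12c_l^2s^2$. We have $c_l>\frac14>a_l$ and $s<1$. In view of (5.4), it therefore suffices to check that $a_l+b_l<c_l+\frac12c_l^2$. This follows from the table below.

| | $l=3$ | $l=4,5$ | $l\ge6$ |
|---|---|---|---|
| $a_l+b_l$ is less than | $0.28$ | $0.34$ | $0.48$ |
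| $c_l+\frac12c_l^2$ is greater than | $0.30$ | $0.38$ | $0.50$ |

∎

## 6. Gap and stability theorems

We now assemble the estimates according to the value of $d(M)$.

*Proof of Theorem 1.3.* Since $M\not\cong\mathbb{CP}^n$, Theorem 2.2 gives $d(M)\le n$. There are three cases.

- If $d(M)=2$, then (1.3) is Proposition 5.2.
- If $3\le d(M)\le n-1$, then $k,l\ge2$. Proposition 5.3 and Lemma 5.4 give (1.3) with strict inequality.
- If $d(M)=n\ge3$, then (1.3) follows from Lemma 2.1(a) and Theorem 2.2.

Suppose equality holds. In the first case, (5.3) holds for every $\epsilon>0$. In the third case, all the inequalities in Lemma 2.1(a) are equalities. Either way,

$$\int_MdV=2V_{n-1}=e^{\mathcal N}.$$

By Lemma 2.1(a), $f$ is constant. Hence $Rc(\omega)\ge\omega$, and Theorem 2.3(b) identifies $(M,\omega)$. The converse holds because both manifolds have $c_1^n=2n^n$. ∎

*Proof of Theorem 1.1.* Rescale so that $[\omega]=2\pi c_1(M)$. Let $f$ solve $Rc(\omega)+\sqrt{-1}\partial\bar\partial f=\omega$ with $\int e^{-f}dV=1$. The inequality and its equality case follow from Lemma 2.1(b) and Theorem 1.3. ∎

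In the remaining proofs we keep this normalization and this choice of $f$.

*Proof of Theorem 1.2.* We use the following theorem of Perelman and Tian–Zhu (see [TZ], [CS]). On a Fano manifold that admits a Kähler–Einstein metric, the normalized flow from any Fano metric converges smoothly and exponentially to a Kähler–Einstein metric. By [BM], this limit is unique up to automorphisms and scaling.

(a) If $M\not\cong\mathbb{CP}^n$, Theorem 1.1 gives strict inequality. If $M\cong\mathbb{CP}^n$, apply Lemma 2.1(a) and (b). Equality forces $f$ to be constant, so $g$ is a Fubini–Study metric.

(b) Theorem 1.1 gives $M\cong\mathbb{CP}^n$, and convergence follows. The Kähler–Einstein metric on $Q^n$ shows that $\epsilon_n$ cannot be enlarged.

(c) Suppose $M\not\cong\mathbb{CP}^n$ and $\boldsymbol\nu(M,g)>\boldsymbol\nu(Q^n)-\epsilon$, where $\epsilon$ is small. Then $\mathcal N>\log(2V_{n-1})-\epsilon$.

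The strict inequality in Lemma 5.4 forces $d(M)\in\{2,n\}$. By (5.3), or by Lemma 2.1(a) and Theorem 2.2, we have $|c_1^n-2n^n|\le\psi(\epsilon|n)$. Since $c_1^n$ is an integer, it equals $2n^n$.

We next show that $M$ is K-semistable. Take $L=-K_M$. Let $E$ be a prime divisor over $M$, with log discrepancy $A_M(E)$ and expected vanishing order $S(E)$. Put $v=\operatorname{ord}_E/A_M(E)$.

On a smooth variety, the log canonical threshold of a divisor is at least the reciprocal of its largest multiplicity. So (2.1) gives $0\le v\le Cm$ on $\mathcal R_m$.

Near a general point of $E=\{z_1=0\}$, consider the region $|z_1|\le r_0e^{-t/(2A_M(E))}$. Its image in $M$ has volume comparable to $e^{-t}$, and $|s|^2\le C_se^{-tv(s)}$ there. By Lemma 3.2(b), $\Lambda(v)\le1$.

Since $Z(0)=2V_{n-1}$, Proposition 3.3 gives

$$-\epsilon\le H(tv)-\log Z(0)\le t-t\,\frac{S(E)}{A_M(E)}+\frac{C^2t^2}2 .$$

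Taking $t=\sqrt\epsilon/C$, we conclude that

$$\delta(M):=\inf_E\frac{A_M(E)}{S(E)}\ge\frac1{1+2C\sqrt\epsilon}.$$

The function $\min\{1,\delta\}$ is constructible in families of Fano manifolds [BLX]. By boundedness, it takes only finitely many values in dimension $n$. Hence $\delta(M)\ge1$ if $\epsilon$ is small enough in terms of $n$. This is the valuative criterion for K-semistability (see [LM, Theorem 2.1]).

Theorem 2.3(a) now identifies $M$, and convergence of the flow follows as before. ∎

*Proof of Theorem 1.4.* Put $\Theta_j=e^{-j}V_j$. Lemma 2.1(b), Propositions 5.2 and 5.3, and Lemma 5.4 give

$$e^{\boldsymbol\nu(M,g)}\le\frac4e\,\Theta_k\Theta_l .$$

This is the first assertion.

Let $j=\min\{k,l\}$. Stirling's inequality gives $\Theta_j\le e/\sqrt{2\pi(j+1)}$. Since $e\le(1+1/i)^{i+1/2}$, we also have

$$\frac{\Theta_{n-j}}{\Theta_n}=\prod_{i=n-j+1}^n\frac e{(1+1/i)^i}\le\sqrt{\frac{n+1}{n-j+1}}\le\sqrt2 .$$

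Therefore

$$e^{\boldsymbol\nu(M,g)-\boldsymbol\nu(\mathbb{CP}^n)}\le\frac4{\sqrt{\pi(j+1)}} .$$

As $j+1=\min\{d,n+2-d\}$, the second assertion follows. ∎

## 7. Further Questions

Our argument depends on holomorphic sections. It does not address Conjecture 9.3 of [W], which predicts that the round sphere maximizes $\boldsymbol\nu$ among closed Riemannian manifolds. See [BW] for the status of that conjecture. Two questions in the Kähler setting remain close to the present methods.

**Question 7.1.** Can the term $\log(4/e)$ be removed from Theorem 1.4? Proposition 5.2 shows that it can when $d=2$.

**Question 7.2.** Does the bound (1.1) hold for Kähler–Ricci solitons on all singular $\mathbb Q$-Fano varieties? Our proof uses a minimal rational curve contained in the smooth locus.
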